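\documentclass[letterpaper,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\Z{{\mathbf Z}}
\def\Q{{\mathbf Q}}
\def\R{{\mathbf R}}
\def\C{{\mathbf C}}
\def\A{{\mathbf A}}
\def\PP{{\mathbf P}}
\def\be{{\mathbf e}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cO{\mathcal{O}}
\def\cZ{\mathcal{Z}}
\def\ta{\widetilde{\alpha}}
\def\tb{\widetilde{b}}

\begin{document}

\title[Fiber integrals and $k$-rationality]{Fiber integrals, the minimal exponent, and $k$-rationality for local complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z$ be a complete intersection in a smooth complex variety $X$, given as the zero fiber of $f\colon X\to\C^r$. Chen, Dirks, and Musta\c{t}\u{a} proved that $k$-rationality of $Z$ is equivalent to the inequality $\ta(Z)>k+r$ for the minimal exponent. We show that both conditions hold precisely when the fiber integrals of $f$ near $Z$ are of class $C^{2k}$, and we extend this criterion from integral thresholds to all real ones. The fiber integrals are of class $C^m$ if and only if $\ta(Z)>r+m/2$, their critical H\"older exponent is $2(\ta(Z)-r)$, and we determine the exact logarithmic factor at this exponent. The main tool is an estimate for complex oscillatory integrals that is uniform in algebraic families.
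\end{abstract}

\maketitle

\section{Introduction}

Rational singularities are the first step in a sequence of increasingly restrictive conditions studied by Friedman and Laza \cite{FL}. Let $Z$ be a complex algebraic variety and let $\pi\colon\widetilde Z\to Z$ be a resolution that does not change the smooth locus, such that the reduced preimage $D$ of the singular locus is a simple normal crossing divisor. The singularities of $Z$ are \emph{$k$-rational} if
$$\Omega_Z^p\overset{\simeq}\longrightarrow\R\pi_*\Omega^p_{\widetilde Z}(\log D)\quad\text{for}\quad 0\leq p\leq k.$$

When $Z$ is a local complete intersection of pure codimension $r$ in a smooth variety, this property is governed by the \emph{minimal exponent} $\ta(Z)$ of \cite{Sai2} and \cite{CDMO}. Chen, Dirks, and Musta\c{t}\u{a} \cite[Theorem~1.1]{CDM} showed that
\begin{equation}\label{eq_CDM}
Z\text{ has $k$-rational singularities}\iff\ta(Z)>k+r,
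\end{equation}
the hypersurface case being due to Saito \cite[Appendix]{FL} and to Musta\c{t}\u{a} and Popa \cite{MP3}. Later work includes a minimal exponent on singular ambient varieties \cite{DP} and a description of $k$-rationality by reduction modulo $p$ \cite{KW}.

The equivalence (\ref{eq_CDM}) only involves the round-up of $\ta(Z)$. In this paper we add to it a third, analytic condition, which makes sense for every real threshold and detects the exact value of $\ta(Z)$.

We work locally. Let $X$ be a smooth, irreducible complex variety of dimension $n$, and let $f=(f_1,\ldots,f_r)\colon X\to\A^r$ be a morphism whose scheme-theoretic fiber $Z=f^{-1}(0)$ has pure codimension $r$. A \emph{test measure} on a complex manifold is a complex measure with $C^\infty$, compactly supported density. If $\mu$ is a test measure on $X$, then $f_*\mu$ has a density on $\C^r$, whose value at a regular value $t$ is obtained by integrating over $f^{-1}(t)$. We identify $f_*\mu$ with this density and call it a \emph{fiber integral}. Given $x_0\in Z$, we say that the fiber integrals have some property \emph{near $x_0$} if there is a neighborhood $V$ of $x_0$, in the classical topology, such that $f_*\mu$ has this property for all test measures $\mu$ on $V$.

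Our main theorem reads as follows.

\begin{thm}\label{thm_main}
For every $x_0\in Z$ and every integer $m\geq 0$, the fiber integrals of $f$ are of class $C^m$ near $x_0$ if and only if
$$\ta_{x_0}(Z)>r+\tfrac m2.$$
In particular, for every integer $k\geq 0$, the following are equivalent:
\begin{enumerate}
\item[(a)] $Z$ is reduced, with $k$-rational singularities, in a neighborhood of $x_0$;
\item[(b)] $\ta_{x_0}(Z)>k+r$;
\item[(c)] the fiber integrals of $f$ are of class $C^{2k}$ near $x_0$.
\end{enumerate}
\end{thm}

The equivalence of (a) and (b) is (\ref{eq_CDM}), which we use and do not reprove. The theorem has the following global form.

\begin{cor}\label{cor_FRS}
A morphism $f\colon X\to S$ of smooth, irreducible complex varieties is flat, with reduced fibers having $k$-rational singularities, if and only if $f_*\mu$ has a density of class $C^{2k}$ for every test measure $\mu$ on $X$.
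\end{cor}

For $k=0$, this characterization was discovered by Aizenbud and Avni \cite{AA} over non-Archimedean local fields; for the Archimedean version, see \cite{Rei} and \cite{GHS}. For $r=1$, Theorem~\ref{thm_main} can be read off from Barlet's asymptotic expansion \cite{Bar} and a theorem of Davis, L\H{o}rincz, and Yang \cite{DLY}, which extends a result of Loeser \cite{Loe} on isolated singularities. We use both \cite{Bar} and \cite{DLY}. For $r\geq 2$, the critical values of $f$ can form a singular hypersurface, and one has to control all the ways of approaching it at once. To our knowledge, the theorem is new when $r\geq 2$ and $m\geq 1$.

We next give the exact regularity. Write $P_ju$ for the Littlewood--Paley component of $u$ at frequency $2^j$ (see Section~\ref{sec_Fourier}). For $s\in\R$, a compactly supported distribution $u$ belongs to the H\"older--Zygmund class $\cC^s$ if $\|P_ju\|_\infty=O(2^{-js})$ as $j\to\infty$. For nonintegral $s>0$, this is the usual H\"older class. At a singular point $x_0\in Z$, let $\theta_{x_0}(Z)\geq 1$ be the multiplicity of $-\ta_{x_0}(Z)$ as a root of the reduced Bernstein--Sato polynomial of $y_1f_1+\cdots+y_rf_r$ along $\{x_0\}\times(\A^r\smallsetminus\{0\})$.

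\begin{thm}\label{thm_sharp}
Let $x_0$ be a singular point of $Z$, and put $\sigma=2(\ta_{x_0}(Z)-r)$ and $\theta=\theta_{x_0}(Z)$. The fiber integrals of $f$ near $x_0$ satisfy
\begin{equation}\label{eq_sharp}
\|P_j(f_*\mu)\|_\infty=O\big(2^{-j\sigma}j^{\theta-1}\big)\quad\text{as}\quad j\to\infty.
\end{equation}
Moreover, every neighborhood of $x_0$ carries a test measure for which $O$ cannot be replaced by $o$.
\end{thm}

When $\sigma>0$, the estimate says that the finite differences of $f_*\mu$ of order $>\sigma$ and step $h$ are $O\big(|h|^\sigma|\log|h||^{\theta-1}\big)$, uniformly on $\C^r$. Recall that $k$-Du Bois singularities correspond to the inequality $\ta(Z)\geq k+r$, by \cite{MP2} and \cite{CDMO}. The next statement is thus immediate from Theorem~\ref{thm_sharp}.

\begin{cor}\label{cor_Holder}
With the above notation, the fiber integrals near $x_0$ lie in $\cC^s$ if and only if either $s<\sigma$, or $s=\sigma$ and $\theta=1$. In particular, $Z$ is reduced and $k$-Du Bois in a neighborhood of $x_0$ if and only if they lie in $\cC^s$ for all $s<2k$.
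\end{cor}

Since Theorem~\ref{thm_main} applies to any presentation of $Z$, it also gives the regularity of $L^2$ metrics in families over a base of any dimension.

\begin{cor}\label{cor_metric}
Let $\cZ\to S$ be a flat, proper morphism of complex varieties, with $S$ smooth and irreducible and with smooth general fiber. Suppose that the fiber $Z_{s_0}$ is a local complete intersection with $k$-rational singularities. If $\omega$ and $\omega'$ are sections of $\omega_{\cZ/S}$ around $Z_{s_0}$, then the function $s\mapsto\int_{Z_s}\omega\wedge\overline{\omega'}$, defined where $Z_s$ is smooth, extends to a function of class $C^{2k}$ around $s_0$.
\end{cor}

These results rest on the following uniform estimate. We put $\be(z)=\exp(z-\overline z)$, a unitary character of $\C$. For a nonconstant function $h$, we write $\ta_P(h)$ for the minimal exponent of $h-h(P)$ at $P$.

\begin{thm}\label{thm_uniform}
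Let $Y$ and $T$ be smooth, irreducible varieties, and let $F$ be a regular function on $Y\times T$ such that every $F_v=F(-,v)$ is nonconstant. Let $A\subseteq Y$ and $B\subseteq T$ be compact, and let $\alpha\in\Q_{>0}$ be such that $\ta_P(F_v)\geq\alpha$ for all $(P,v)\in A\times B$. Fix a smooth volume form $dy$ on $Y$ and an integer $M>2\dim(Y)+2\alpha$. For every $\epsilon>0$, there is $C_\epsilon$ such that
$$\left|\int_Y\be(\tau F_v)\,\varphi\,dy\right|\leq C_\epsilon\|\varphi\|_{C^M}|\tau|^{-2\alpha+\epsilon}$$
for all $v\in B$, all $\tau\in\C$ with $|\tau|\geq 1$, and all $\varphi$ of class $C^M$ supported in $A$.
\end{thm}

Whether the decay rate of an oscillatory integral persists uniformly under deformations of the phase is a question of Arnold (see \cite[Chapter~6]{AGV}). For real phases, the answer is positive in two variables \cite{Kar} and negative in three \cite{Var}. Theorem~\ref{thm_uniform} gives a positive answer, up to $\epsilon$, for algebraic families of complex phases. It is an analogue for the minimal exponent of the stability theorems for integrals of $|h|^{-2c}$ in \cite{PS} and \cite{DK}.

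The proof is an instance of the familiar method of high moments. An even moment of the integral, taken with respect to the parameter, is again an oscillatory integral, and the minimal exponent of its phase grows linearly with the order of the moment. This is enough for Theorem~\ref{thm_main}. To remove the $\epsilon$ in Theorem~\ref{thm_sharp}, we reduce to arcs using subanalytic geometry and apply Olano's restriction theorem for weighted Hodge ideals \cite{Ola}. Our arguments are Archimedean, and we do not obtain a $p$-adic version of Corollary~\ref{cor_FRS} for $k\geq 1$.

\medskip

\noindent{\bf Outline of the paper}. Section~\ref{sec_background} collects the results we rely on and treats the case of a single phase. Theorem~\ref{thm_uniform} is proved in Section~\ref{sec_uniform}. Section~\ref{sec_main} contains the proofs of Theorem~\ref{thm_main}, of Corollaries~\ref{cor_FRS} and \ref{cor_metric}, and of the optimality assertion in Theorem~\ref{thm_sharp}. The estimate (\ref{eq_sharp}) is proved in Section~\ref{sec_sharp}.

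\section{Background material}\label{sec_background}

Varieties are defined over $\C$, and smooth varieties are assumed irreducible. Neighborhoods and compact sets refer to the classical topology. The letter $C$ denotes constants that may change from line to line.

\subsection{The minimal exponent and its multiplicity}
Let $h$ be a nonconstant regular function on a smooth variety $Y$, and let $P\in Y$. We denote by $\tb_{h,P}(s)$ the Bernstein--Sato polynomial of $h-h(P)$ at $P$, divided by $s+1$. If $P$ is a critical point of $h$, the largest root of $\tb_{h,P}$ is the negative rational number $-\ta_P(h)$, and we denote its multiplicity by $\theta_P(h)$. Otherwise $\ta_P(h)=\infty$.

Given $\alpha\in\Q_{>0}$ and $d\in\Z_{\geq 0}$, we say that $h$ is \emph{$(\alpha,d)$-mild at $P$} if
$$\ta_P(h)>\alpha,\quad\text{or}\quad\ta_P(h)=\alpha\ \text{ and }\ \theta_P(h)\leq d+1.$$

For $f$ and $Z$ as in the Introduction, consider $g=y\cdot f=\sum_iy_if_i$ on $X\times(\A^r\smallsetminus\{0\})$. By \cite[Theorem~1.1]{CDMO}, $\ta(Z)$ is the minimal exponent of the hypersurface defined by $g$. Since $g$ is homogeneous in $y$ and $\PP^{r-1}$ is proper, shrinking $X$ around $x_0\in Z$ gives
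\begin{equation}\label{eq_g}
\ta_{x_0}(Z)=\min_{y\neq 0}\ta_{(x_0,y)}(g).
\end{equation}
This number is finite precisely when $x_0$ is a singular point. In that case, $\theta_{x_0}(Z)$ is by definition the largest $\theta_{(x_0,y)}(g)$ among the $y$ that achieve the minimum. If $\ta_{x_0}(Z)\geq r$, then $Z$ is reduced around $x_0$ by \cite[Remark~4.2]{CDMO}.

\subsection{Littlewood--Paley components}\label{sec_Fourier}
We normalize the Fourier transform on $\C^r$ by $\widehat u(y)=\int\be(y\cdot t)u(t)\,dt$, so that $u(t)=\pi^{-2r}\int\be(-y\cdot t)\widehat u(y)\,dy$. Fix a smooth function $\chi$, supported in
$$\cA=\{y\in\C^r\mid\tfrac12\leq|y|\leq 2\},$$
with $\sum_{j\in\Z}\chi(2^{-j}y)=1$ for $y\neq 0$. If $u$ is a compactly supported distribution, $P_ju$ is the function with Fourier transform $\chi(2^{-j}y)\widehat u(y)$.

We need two elementary facts. First, if $\sum_{j\geq 0}2^{jm}\|P_ju\|_\infty<\infty$, then $u$ is of class $C^m$, by Bernstein's inequality. Second, if $u$ is of class $C^m$, then $\|P_ju\|_\infty=o(2^{-jm})$. This follows from Taylor's formula, since all moments of $\widehat\chi$ vanish.

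\subsection{Oscillatory integrals with a fixed phase}
Let $h$ be a nonconstant regular function on a smooth variety $Y$. We use the following two theorems.

\begin{thm}[\cite{Bar}, see also \cite{BM}]\label{thm_Barlet}
For test measures $\mu$ supported in a fixed compact subset of $Y$, there is an asymptotic expansion at $0\in\C$
$$(h_*\mu)(z)\sim\sum_{a,b,i}c_{a,b,i}(\mu)\,z^a\overline z^b(\log|z|)^i,$$
which can be differentiated term by term. Here $a,b\in\Q$, $a-b\in\Z$, and $i\in\Z_{\geq 0}$. The index set does not depend on $\mu$ and has finitely many elements with $a+b$ below any given bound. The coefficients depend continuously on $\mu$.
\end{thm}

\begin{thm}[\cite{DLY}]\label{thm_DLY}
Let $P$ be a critical point of $h$ with $h(P)=0$. On every sufficiently small neighborhood of $P$, the meromorphic family of distributions $|h|^{2s}/\Gamma(s+1)$ has a pole of order exactly $\theta_P(h)$ at $s=-\ta_P(h)$.
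\end{thm}

We translate these into a statement on $I_\mu(\tau)=\int\be(\tau h)\,d\mu$. The argument is of a standard type.

\begin{prop}\label{prop_single}
Let $P$ be a critical point of $h$ with $h(P)=0$, and put $\alpha=\ta_P(h)$ and $\theta=\theta_P(h)$. There are a neighborhood $V$ of $P$ and a distribution $c$ on $V$, whose support contains $P$, such that for every test measure $\mu$ on $V$ we have
$$I_\mu(\tau)=\big(c(\mu)+o(1)\big)|\tau|^{-2\alpha}(\log|\tau|)^{\theta-1}\quad\text{as}\quad|\tau|\to\infty.$$
\end{prop}

\begin{proof}
Write $\tb=\tb_{h,P}$. Choose a coordinate neighborhood $V$ on which $0$ is the only critical value of $h$ and on which $(s+1)\tb(s)h^s=Q(s)h^{s+1}$ for some $Q\in\cD_V[s]$. Since $Q(-1)$ kills $1$, we can write $Q(s)=(s+1)Q_0(s)+\sum_iQ_i\partial_i$, with $Q_i\in\cD_V$ for $i\geq 1$. Hence
$$\tb(s)h^s=Q_0(s)\,h\cdot h^s+\sum_iQ_i\,(\partial_ih)\,h^s.$$
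Let $E=\tau\partial_\tau$. The $\cO_V$-linear map sending $s(s-1)\cdots(s-j+1)h^{s-j}$ to $\tau^j\be(\tau h)$, for all $j\geq 0$, is $\cD_V$-linear and turns $s$ into $E$. Moreover, $h\,\be(\tau h)=\tau^{-1}E\,\be(\tau h)$ and $(\partial_ih)\be(\tau h)=\tau^{-1}\partial_i\be(\tau h)$. It follows that
$$\tb(E)\,\be(\tau h)\in\tau^{-1}\cD_V[E]\,\be(\tau h).$$
Put $b_N(E)=\prod_{i=0}^{N-1}\tb(E+i)$. Iterating and integrating by parts, we get
\begin{equation}\label{eq_bN}
b_N(E)I_\mu=\tau^{-N}\sum_jE^jI_{\mu_j}
\end{equation}
for finitely many test measures $\mu_j$ on $V$.

The function $I_\mu$ is the Fourier transform of the integrable function $h_*\mu$, which is smooth away from $0$. By Theorem~\ref{thm_Barlet}, it has a termwise differentiable expansion at infinity
$$I_\mu(\tau)\sim\sum_{a+b>0}\tau^{-a}\overline\tau^{-b}p_{a,b}(\log|\tau|),$$
where the $p_{a,b}$ are polynomials. In particular, the right-hand side of (\ref{eq_bN}) is $O(|\tau|^{-N})$, so each term of the expansion is killed by $b_N(E)$ for $N\gg 0$. If $p_{a,b}\neq 0$, then $-a$ is thus a root of $b_N$ of multiplicity $>\deg(p_{a,b})$. Therefore $a\geq\alpha$, and $\deg(p_{a,b})\leq\theta-1$ if $a=\alpha$. Since $\overline{I_\mu(\tau)}=I_{\overline\mu}(-\tau)$, we also have $b\geq\alpha$. This gives the asymptotic formula, and $c$ is a distribution because it is a limit of distributions.

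To see that $P$ lies in the support of $c$, start with the identity
$$\int_\C e^{-\lambda|\tau|^2}I_\mu(\tau)\,d\tau=\frac\pi\lambda\int e^{-|h|^2/\lambda}\,d\mu.$$
Multiplying by $\lambda^s$, with $s<0$ close to $0$, and integrating over $\lambda>0$, we obtain
$$\int_\C|\tau|^{-2s-2}I_\mu(\tau)\,d\tau=\frac{\pi\,\Gamma(-s)}{\Gamma(s+1)}\int|h|^{2s}\,d\mu.$$
By analytic continuation, this holds for $-\alpha<{\rm Re}(s)<0$. If $c$ vanished near $P$, the left-hand side would be $o\big((s+\alpha)^{-\theta}\big)$ as $s$ decreases to $-\alpha$, for all $\mu$ supported near $P$. This contradicts Theorem~\ref{thm_DLY}.
\end{proof}

Near a noncritical point, $I_\mu$ decays faster than every power of $|\tau|$. A partition of unity and the Banach--Steinhaus theorem thus give the following bound, which is trivial for $|\tau|\leq 1$.

\begin{cor}\label{cor_single}
If $h$ is $(\alpha,d)$-mild at every point of a compact set $A$, then there are $C$ and $N$ such that for all test measures $\mu$ supported in $A$ and all $\tau\neq 0$, we have
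$$|I_\mu(\tau)|\leq C\|\mu\|_{C^N}|\tau|^{-2\alpha}\log^d(2+|\tau|).$$
\end{cor}

\subsection{Sums, restriction, and semicontinuity}
If one ignores $d$, the next lemma consists of known properties of the minimal exponent (see \cite{Sai2}, \cite[Theorem~E]{MP1}, and \cite[Theorem~1.2]{CDMO}). The refinement involving $d$ is only needed in Section~\ref{sec_sharp}.

\begin{lem}\label{lem_mild}
All functions below are assumed nonconstant.
\begin{enumerate}
\item[(i)] If $h_i$ is $(\alpha_i,d_i)$-mild at $P_i\in Y_i$ for $i=1,2$, then the function $h_1+h_2$ on $Y_1\times Y_2$ is $(\alpha_1+\alpha_2,d_1+d_2)$-mild at $(P_1,P_2)$.
\item[(ii)] If $Y'\subseteq Y$ is a smooth subvariety and $h|_{Y'}$ is $(\alpha,d)$-mild at $P\in Y'$, then so is $h$.
\item[(iii)] If $F$ is a regular function on $Y\times T$, then the set of those $(P,v)$ such that $F_v$ is $(\alpha,d)$-mild at $P$ is Zariski open.
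\end{enumerate}
\end{lem}

\begin{proof}
For (i), apply Corollary~\ref{cor_single} in each of the two variables and compare the resulting bound with Proposition~\ref{prop_single} for $h_1+h_2$.

If $N\geq 2$, then Proposition~\ref{prop_single} gives test measures, supported arbitrarily close to $0\in\C$, for which the oscillatory integral of $z^N$ is asymptotic to $|\tau|^{-2/N}$. Using product measures, we see that $h$ is $(\alpha,d)$-mild at $P$ if and only if $h+z^N$ is $(\alpha+\frac1N,d)$-mild at $(P,0)$. In (ii) and (iii), we may thus add $z_1^N+\cdots+z_l^N$ to all functions, for suitable $l,N\geq 2$. Hence we may assume that $\alpha=p+1$ is an integer and that all level hypersurfaces are reduced.

Suppose that $h(P)=0$ and let $D$ be the divisor of $h$. The weighted Hodge ideals of $D$ are defined by
$$F_pW_{\dim(Y)+l}\,\cO_Y(*D)=I_p^{W_l}(D)\otimes\cO_Y\big((p+1)D\big).$$
We claim that
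\begin{equation}\label{eq_weighted}
h\text{ is $(p+1,d)$-mild at }P\iff I_p^{W_{d+2}}(D)_P=\cO_{Y,P}.
\end{equation}
Let $B_h=\cO_{Y,P}[\partial_t]\delta$ be the graph module. We put $s=-\partial_tt$ and index the $V$-filtration so that $s+\lambda$ is nilpotent on ${\rm Gr}_V^\lambda$. By \cite{Sai2}, the module $\widetilde B_h=B_h[\partial_t^{-1}]$ carries a microlocal $V$-filtration, which satisfies $\partial_tV^\lambda=V^{\lambda-1}$ and induces $V^\lambda B_h$ for $\lambda\leq 1$. Furthermore, $\tb_{h,P}$ is the minimal polynomial of $s$ on $G/\partial_t^{-1}G$, where $G=\cD_{Y,P}[s,\partial_t^{-1}]\delta$, and $\delta\in V^\alpha\widetilde B_h$ if and only if $\ta_P(h)\geq\alpha$. In that case, the generalized $(-\alpha)$-eigenspace of $s$ on $G/\partial_t^{-1}G$ is ${\rm Gr}_V^\alpha G$, which is generated by the class of $\delta$. Therefore $h$ is $(\alpha,d)$-mild at $P$ if and only if $\delta\in V^\alpha\widetilde B_h$ and $(s+\alpha)^{d+1}\delta\in V^{>\alpha}\widetilde B_h$.

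For $\alpha=p+1$, these conditions say that $\partial_t^p\delta\in V^1B_h$ and $s^{d+1}\partial_t^{p+1}\delta\in V^{>0}B_h$. Since $t\colon{\rm Gr}^0_VB_h\to{\rm Gr}^1_VB_h$ is injective, they are equivalent to
\begin{equation}\label{eq_V}
\partial_t^p\delta\in V^1B_h\quad\text{and}\quad(t\partial_t)^{d+2}\partial_t^p\delta\in V^{>1}B_h.
\end{equation}
On the other hand, by \cite[Theorem~A]{Ola}, the ideal $I_p^{W_l}(D)$ consists of the sums $\sum_{j=0}^pj!\,h^{p-j}v_j$, where $v=\sum_{j=0}^pv_j\partial_t^j\delta$ lies in $V^1B_h$ and $(t\partial_t)^lv\in V^{>1}B_h$. Thus (\ref{eq_V}) implies that $I_p^{W_{d+2}}(D)$ is trivial at $P$. Conversely, if this ideal is trivial, then there is such a $v$ with $v_p$ a unit. The Hodge ideal $I_p(D)$ is then trivial as well, so $\partial_t^j\delta\in V^1B_h$ for all $j\leq p$ by \cite{MP1}. As $t\partial_t\cdot\partial_t^j\delta\in V^2B_h$ for $j<p$, we obtain (\ref{eq_V}). This proves (\ref{eq_weighted}).

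The restriction theorem in \cite{Ola} states that $I_p^{W_l}(D|_H)\subseteq I_p^{W_l}(D)\cdot\cO_H$ for every smooth hypersurface $H\not\subseteq D$ such that $D|_H$ is reduced. Together with (\ref{eq_weighted}), it gives (ii) by induction on the codimension.

For (iii), we take $Y\times T$ as the new parameter space. We may thus assume that we have a section $v\mapsto P(v)$ along which $F$ vanishes, and we must show that the set $T^\circ$ of those $v$ with $F_v$ mild at $P(v)$ is open. It is enough to show that if an irreducible closed subset $T'$ meets $T^\circ$, then $T^\circ$ contains a dense open subset of $T'$. Pull back the family to a resolution $\widetilde T$ of $T'$, and let $D$ be the divisor of $F$ on $Y\times\widetilde T$. By (ii) and (\ref{eq_weighted}), the ideal $I_p^{W_{d+2}}(D)$ is trivial at some point of the section, hence at its general point. A general fiber of $Y\times\widetilde T\to\widetilde T$ is noncharacteristic for $\cO(*D)$, so restriction to it is compatible with the Hodge and weight filtrations \cite[Lemma~2.25]{Sai1}. The weighted Hodge ideal of this fiber is therefore trivial at the section, and we conclude by (\ref{eq_weighted}).
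\end{proof}

\subsection{Constructible functions}\label{sec_constr}
By subanalytic we mean globally subanalytic. A real function is \emph{constructible} if it is a polynomial in subanalytic functions and in logarithms of positive subanalytic functions. We use the following two facts.

\begin{enumerate}
\item[(C1)] If $H(x,v)$ is subanalytic and is integrable in $x$ for every $v$, then $v\mapsto\int H(x,v)\,dx$ is constructible (see \cite{CLR} and \cite{CM1}).
\item[(C2)] Given finitely many subanalytic functions on a bounded, open, subanalytic set $\Sigma\subseteq\R^l$, there are finitely many analytic maps $[0,1]^l\to\overline\Sigma$ with the following properties. They map $(0,1)^l$ into $\Sigma$, and these images have dense union. On $(0,1)^l$, each of the functions pulls back either to $0$ or to a Laurent monomial times a nowhere vanishing analytic function on $[0,1]^l$. This is rectilinearization (see \cite{Par} and \cite{CM2}).
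\end{enumerate}

\section{Uniform estimates for oscillatory integrals}\label{sec_uniform}

\begin{proof}[Proof of Theorem~\ref{thm_uniform}]
By compactness and a partition of unity, it is enough to prove the estimate for $\varphi$ supported near some $P_0\in A$ and for $v$ near some $v_0\in B$. We may assume that $Y$ has algebraic coordinates $y=(y_1,\ldots,y_e)$ and that $dy$ is the corresponding Lebesgue measure.

We enlarge the family by linear terms. For $w=(v,\xi)\in T\times\A^e$, let $F_w=F_v+\xi\cdot y$, and put $l=\dim(T)+e$. By Lemma~\ref{lem_mild}(iii), there are relatively compact coordinate neighborhoods $V$ of $P_0$ and $U$ of $(v_0,0)$ such that
$$\ta_P(F_w)\geq\alpha\quad\text{for all}\quad(P,w)\in V\times U.$$
Fix $\psi\in C_c^\infty(V)$ equal to $1$ near $P_0$, and put $J(w,\tau)=\int\be(\tau F_w)\,\psi\,dy$. Fix also a nonnegative $\eta\in C_c^\infty(U)$ that is equal to $1$ on a neighborhood of a closed ball $U'$ centered at $(v_0,0)$.

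\medskip

\noindent{\bf Step 1. Moments}. For every $m\geq 1$, the integral $\int|J(w,\tau)|^{2m}\eta(w)\,dw$ is an oscillatory integral on $Y^{2m}\times T\times\A^e$. Its amplitude is supported in $V^{2m}\times U$ and does not depend on $\tau$, and its phase is the regular function
$$\Phi(P_1,\ldots,P_{2m},w)=\sum_{i=1}^mF_w(P_i)-\sum_{i=m+1}^{2m}F_w(P_i).$$
For fixed $w\in U$, the function $\Phi(-,w)$ has minimal exponent $\geq 2m\alpha$ at every point of $V^{2m}$, by Lemma~\ref{lem_mild}(i). By Lemma~\ref{lem_mild}(ii), the same holds for $\Phi$ at every point of $V^{2m}\times U$. Corollary~\ref{cor_single} gives
\begin{equation}\label{eq_moment}
\int|J(w,\tau)|^{2m}\eta(w)\,dw\leq C_m|\tau|^{1-4m\alpha}\quad\text{for}\quad|\tau|\geq 1.
\end{equation}

\noindent{\bf Step 2. A pointwise bound}. On $U$ we have $|J|\leq C$ and $|\nabla_wJ|\leq C|\tau|$. Let $w\in U'$ and put $\lambda=|J(w,\tau)|$. There is $c>0$, independent of $w$ and $\tau$, such that $|J(-,\tau)|\geq\lambda/2$ and $\eta=1$ on the ball of radius $c\lambda/|\tau|$ around $w$. Hence (\ref{eq_moment}) implies
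$$\lambda^{2m+2l}\leq C_m'|\tau|^{2l+1-4m\alpha}.$$
Since $l$ does not depend on $m$, the ratio $(2l+1-4m\alpha)/(2m+2l)$ tends to $-2\alpha$ as $m\to\infty$. Taking $m$ large, we get
\begin{equation}\label{eq_J}
|J(w,\tau)|\leq C_\epsilon|\tau|^{-2\alpha+\epsilon}\quad\text{for}\quad w\in U',\ |\tau|\geq 1.
\end{equation}

\noindent{\bf Step 3. Arbitrary amplitudes}. If $\varphi$ is supported where $\psi=1$, then Fourier inversion gives
$$\int\be(\tau F_v)\,\varphi\,dy=\pi^{-2e}\int\widehat\varphi(\xi)\,J\big((v,-\xi/\tau),\tau\big)\,d\xi,$$
and we have $|\widehat\varphi(\xi)|\leq C\|\varphi\|_{C^M}(1+|\xi|)^{-M}$. There is $c'>0$ such that (\ref{eq_J}) applies whenever $v$ is close to $v_0$ and $|\xi|\leq c'|\tau|$. For the remaining $\xi$ we use $|J|\leq C$. Their contribution is at most $C\|\varphi\|_{C^M}|\tau|^{2e-M}$, and $2e-M<-2\alpha$. This gives the desired estimate.
\end{proof}

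\section{Characterization of $k$-rationality via fiber integrals}\label{sec_main}

From now on, $x_0$ is a singular point of $Z$, and we put
$$\alpha=\ta_{x_0}(Z),\qquad d=\theta_{x_0}(Z)-1,\qquad\sigma=2(\alpha-r).$$
For $t\in\C^r$, consider the function $g_t(x,y)=y\cdot\big(f(x)-t\big)$. By (\ref{eq_g}), $g_0$ is $(\alpha,d)$-mild at all points of the compact set $\{x_0\}\times\cA$. By Lemma~\ref{lem_mild}(iii), we can choose an open coordinate cube $V$ around $x_0$, relatively compact in its chart, and an open ball $B$ around $0\in\C^r$ such that
\begin{equation}\label{eq_VB}
g_t\text{ is $(\alpha,d)$-mild on }\overline V\times\cA\quad\text{for all }t\in\overline B.
\end{equation}
We may also assume that $f(V)\subseteq\frac12B$. For $\varphi\in C_c^0(V)$ and $\psi\in C_c^\infty(\C^r\smallsetminus\{0\})$, put
$$I_{\varphi,\psi}(t,\tau)=\iint\be(\tau g_t)\,\varphi(x)\psi(y)\,dx\,dy=\int\widehat\psi\big(\tau(f(x)-t)\big)\varphi(x)\,dx.$$
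If $u=f_*(\varphi\,dx)$, then
\begin{equation}\label{eq_LP}
P_ju(t)=\pi^{-2r}2^{2rj}I_{\varphi,\chi}(t,2^j).
\end{equation}

\begin{prop}\label{prop_eps}
With this notation, the following hold.
\begin{enumerate}
\item[(i)] For all $\varphi\in C_c^\infty(V)$ and $\epsilon>0$, we have $\|P_ju\|_\infty=O(2^{-j(\sigma-\epsilon)})$.
\item[(ii)] For every neighborhood $V'\subseteq V$ of $x_0$, there is $\varphi\in C_c^\infty(V')$ such that $\|P_ju\|_\infty$ is not $o(2^{-j\sigma}j^d)$.
\end{enumerate}
\end{prop}

\begin{proof}
For $t\in\overline B$, the bound in (i) follows from (\ref{eq_VB}), (\ref{eq_LP}), and Theorem~\ref{thm_uniform}. For $t\notin B$, the function $|f-t|$ is bounded below on $V$. Since $\widehat\chi$ is a Schwartz function, $P_ju(t)$ then decays faster than every power of $2^{-j}$, uniformly in $t$.

For (ii), choose $y_0\neq 0$ such that $\ta_{(x_0,y_0)}(g_0)=\alpha$ and $\theta_{(x_0,y_0)}(g_0)=d+1$. The distribution $c$ given by Proposition~\ref{prop_single} is nonzero on every neighborhood of $(x_0,y_0)$. Since products span a dense space of test functions, there are $\varphi\in C_c^\infty(V')$ and $\psi$ supported near $y_0$ such that
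\begin{equation}\label{eq_lower}
|I_{\varphi,\psi}(0,\tau)|\asymp|\tau|^{-2\alpha}(\log|\tau|)^d\quad\text{as}\quad|\tau|\to\infty.
\end{equation}
On the other hand,
$$I_{\varphi,\psi}(0,\tau)=\int\widehat\psi(\tau t)u(t)\,dt=\sum_j\int\widehat\psi(\tau t)P_ju(t)\,dt.$$
Only the boundedly many $j$ with $2^j\asymp|\tau|$ contribute, and each term is at most $C|\tau|^{-2r}\|P_ju\|_\infty$ in absolute value. Hence $\|P_ju\|_\infty=o(2^{-j\sigma}j^d)$ would contradict (\ref{eq_lower}).
\end{proof}

Part (ii) is the optimality assertion in Theorem~\ref{thm_sharp}.

\begin{proof}[Proof of Theorem~\ref{thm_main}]
At a smooth point of $Z$, the map $f$ is a submersion and the minimal exponent is infinite, so there is nothing to prove. Let $x_0$ be singular. If $m<\sigma$, then Proposition~\ref{prop_eps}(i) gives $\sum_{j\geq 0}2^{jm}\|P_ju\|_\infty<\infty$, hence $u$ is of class $C^m$ for all $\varphi\in C_c^\infty(V)$. If $m\geq\sigma$, then the fiber integral given by Proposition~\ref{prop_eps}(ii) does not satisfy $\|P_ju\|_\infty=o(2^{-jm})$, hence it is not of class $C^m$. This proves the first assertion. The second follows by taking $m=2k$ and using (\ref{eq_CDM}), since (b) implies that $Z$ is reduced around $x_0$.
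\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_FRS}]
Let $r=\dim(S)$. If $f$ is flat, the equivalence follows from Theorem~\ref{thm_main}, using algebraic coordinates on $S$ and a partition of unity on $X$. It remains to show that $f$ is flat if all $f_*\mu$ are continuous.

Consider a general point of a component of a fiber, and let $c$ be the codimension of this component in $X$. Take $\mu\geq 0$, with positive density at this point. The preimage of a ball of radius $\rho$ around its image contains a tube of radius $\asymp\rho$ around a piece of the component, so its measure is at least a constant times $\rho^{2c}$. Since $f_*\mu$ is bounded, this measure is $O(\rho^{2r})$. Hence $c\geq r$. All nonempty fibers thus have pure codimension $r$, and $f$ is flat.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_metric}]
By properness and a partition of unity, it is enough to treat $\int_{Z_s}\varphi\,\omega\wedge\overline{\omega'}$, with $\varphi$ a cutoff supported near a point of $Z_{s_0}$. Around this point, $\cZ$ is a relative complete intersection in $\A^N\times S$, defined by some $h_1,\ldots,h_c$. Write $\omega$ and $\omega'$ as the residues of $a\,dx/(h_1\cdots h_c)$ and $a'\,dx/(h_1\cdots h_c)$. If $s$ denotes algebraic coordinates centered at $s_0$, then the zero fiber of $f=(h_1,\ldots,h_c,s)$ is locally $Z_{s_0}$. When $Z_s$ is smooth, $(0,s)$ is a regular value of $f$, and our integral is a fixed multiple of the value at $(0,s)$ of $f_*(\varphi\,a\,\overline{a'}\,dx\,ds)$. This function is of class $C^{2k}$ by Theorem~\ref{thm_main}.
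\end{proof}

\section{Optimal regularity in terms of the minimal exponent}\label{sec_sharp}

In this section we prove (\ref{eq_sharp}), keeping the notation of Section~\ref{sec_main}. We first replace $\widehat\chi$ by a rational kernel, in order to use subanalytic geometry. Fix an integer $\ell>\alpha+1$ and put
$$K(w)=\Big(-\sum_{i=1}^r\partial_{w_i}\partial_{\overline w_i}\Big)^\ell(1+|w|^2)^{-r-1},\qquad G_\varphi(t,\rho)=\int K\Big(\frac{f(x)-t}\rho\Big)\varphi(x)\,dx,$$
where $0<\rho<\frac12$. The function $K$ is a polynomial in $(1+|w|^2)^{-1}$, so it extends to a smooth function on $\PP^r$. We also have $K(w)=O(|w|^{-2\ell})$ at infinity.

Writing $(1+|w|^2)^{-r-1}=\frac1{r!}\int_0^\infty a^re^{-a-a|w|^2}da$, we see that $K=\widehat\kappa$, where
$$\kappa(y)=\frac{|y|^{2\ell}}{\pi^r\,r!}\int_0^\infty e^{-a-|y|^2/a}\,da.$$
This function is smooth and positive away from $0$. Let $\kappa_j(y)=2^{2rj}\kappa(2^jy)\chi(y)$. The formula for $\kappa$ shows that for all $N$ and $L$ we have
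\begin{equation}\label{eq_kappa}
\|\kappa_j\|_{C^N}\leq C_N2^{2\ell j}\ \text{ for }j\leq 0\quad\text{and}\quad\|\kappa_j\|_{C^N}\leq C_{N,L}2^{-Lj}\ \text{ for }j\geq 0.
\end{equation}
Moreover,
\begin{equation}\label{eq_Gsum}
G_\varphi(t,\rho)=\sum_{j\in\Z}I_{\varphi,\kappa_j}(t,2^j/\rho).
\end{equation}
We apply Theorem~\ref{thm_uniform} to each term; for small $\epsilon$, its bound holds trivially also when $|\tau|\leq 1$. We get an integer $M_0$ such that for every $\epsilon>0$,
\begin{equation}\label{eq_Geps}
|G_\varphi(t,\rho)|\leq C_\epsilon\|\varphi\|_{C^{M_0}}\,\rho^{2\alpha-\epsilon}\quad\text{for}\quad t\in\overline B,\ \varphi\in C_c^{M_0}(V).
\end{equation}

The next lemma gives the optimal bound along arcs. It uses a degeneration to a sum of functions in separate variables, in the spirit of \cite{DM}.

\begin{lem}\label{lem_arc}
Let $t(z)$ be a $\C^r$-valued holomorphic germ at $0\in\C$, with $t(0)\in\overline B$, and let $q$ be a positive integer. For every $\varphi\in C_c^\infty(V)$, we have
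$$G_\varphi\big(t(z),|z|^q\big)=O\big(|z|^{2q\alpha}\,|\log|z||^d\big)\quad\text{as}\quad z\to 0.$$
\end{lem}

\begin{proof}
Since $|\nabla_tG_\varphi|\leq C/\rho$, we may replace $t(z)$ by a Taylor polynomial of large degree. We thus assume that $t(z)$ is a polynomial.

\medskip

\noindent{\bf Step 1. An auxiliary phase}. For $c\in\C$, consider the function
$$H_c(x,y,x',y',z,w)=g_{t(cz)}(x,y)-g_{t(cz)}(x',y')+wz^q,$$
where $z,w\in\A^1$, and let $P\in(\overline V\times\cA)^2$. The reduced Bernstein--Sato polynomial of $wz^q$ at the origin is $\prod_{i=1}^q(s+\frac iq)$, so this monomial is $(\frac1q,0)$-mild there. By (\ref{eq_VB}) and Lemma~\ref{lem_mild}(i), $H_0$ is $(2\alpha+\frac1q,2d)$-mild at $(P,0,0)$. Given $w_0\in\C$, Lemma~\ref{lem_mild}(iii) shows that the same holds for $H_c$ at $(P,0,c^qw_0)$ when $c\neq 0$ is small. Since $H_c(-,z,w)=H_1(-,cz,c^{-q}w)$, it holds for $H_1$ at $(P,0,w_0)$. By openness and compactness, there is $\delta>0$ such that $H_1$ is $(2\alpha+\frac1q,2d)$-mild on
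$$(\overline V\times\cA)^2\times\{|z|\leq\delta\}\times\{|w|\leq 1\}.$$

\noindent{\bf Step 2. A mean square estimate}. Let $\zeta\geq 0$ be a smooth function supported in $\{|z|\leq\delta\}$ and equal to $1$ near $0$. Let $\eta$ be a smooth function supported in the unit disc, such that $\widehat\eta\geq 0$ everywhere and $\widehat\eta\geq 1$ on the unit disc. For $j\in\Z$, put $\tau=2^j/\rho$ and $R=\max\{1,2^j\}$. We apply Corollary~\ref{cor_single} to the phase $H_1$ and the amplitude
$$\varphi(x)\kappa_j(y)\,\overline{\varphi(x')\kappa_j(y')}\,\zeta(z)\,R^2\eta(Rw).$$
This gives $C$ and $N$, independent of $j$ and $\rho$, such that
$$\int\big|I_{\varphi,\kappa_j}(t(z),\tau)\big|^2\,\widehat\eta(\tau z^q/R)\,\zeta(z)\,dz\leq CR^{N+2}\|\kappa_j\|_{C^N}^2\,\tau^{-4\alpha-2/q}\log^{2d}(2+\tau).$$
The weight $\widehat\eta(\tau z^q/R)\zeta(z)$ is nonnegative, and for small $\rho$ it is $\geq 1$ on the disc $|z|^q\leq\rho$. We take square roots and sum over $j$. The sum converges by (\ref{eq_kappa}), since $2\ell>2\alpha+1/q$. By (\ref{eq_Gsum}) and Minkowski's inequality, we obtain
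\begin{equation}\label{eq_mean}
\int_{|z|^q\leq\rho}\big|G_\varphi(t(z),\rho)\big|^2dz\leq C\rho^{4\alpha+2/q}|\log\rho|^{2d}.
\end{equation}

\noindent{\bf Step 3. The pointwise estimate}. For $c\in[1,2]$, put $\gamma_c(z)=G_\varphi\big(t(z),c|z|^q\big)$. Let $\widetilde X\to X\times\A^1$ be a proper birational morphism, with $\widetilde X$ smooth, that resolves the rational map
$$(x,z)\mapsto[z^q:f(x)-t(z)]\in\PP^r.$$
Since $K$ is smooth on $\PP^r$, the measure
$$K\Big(\frac{f(x)-t(z)}{cz^q}\Big)\varphi(x)\zeta(z)\,dx\,dz$$
pulls back to a test measure on $\widetilde X$, which depends continuously on $c$. As $K$ is radial, its push-forward by $z$ is $\zeta\gamma_c$. Therefore $\gamma_c$ has an expansion as in Theorem~\ref{thm_Barlet}, with coefficients continuous in $c$.

Call a term $z^a\overline z^b(\log|z|)^i$ \emph{large} if $a+b<2q\alpha$, or if $a+b=2q\alpha$ and $i>d$. For small $\lambda>0$, put
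$$S_c(\lambda)=\lambda^{-4q\alpha-2}|\log\lambda|^{-2d}\int_{\lambda\leq|z|\leq 2\lambda}|\gamma_c(z)|^2dz.$$
Distinct terms with the same $a+b$ and $i$ are orthogonal on circles. Hence if a large term occurs in the expansion of $\gamma_c$, then $S_c(\lambda)\to\infty$ as $\lambda\to 0$. On the other hand, the substitution $\rho=c|z|^q$ gives
$$\int_1^2\int_{\lambda\leq|z|\leq 2\lambda}|\gamma_c(z)|^2dz\,dc\leq\lambda^{-q}\int_{\lambda^q}^{2^{q+1}\lambda^q}\int_{|z|^q\leq\rho}\big|G_\varphi(t(z),\rho)\big|^2dz\,d\rho,$$
so $\int_1^2S_c(\lambda)\,dc$ is bounded by (\ref{eq_mean}). By Fatou's lemma, the coefficients of the large terms vanish for almost all $c$. By continuity, they vanish for $c=1$, which proves the lemma.
\end{proof}

We now show that for constructible functions, the exponent of the logarithm is detected on arcs.

\begin{lem}\label{lem_constr}
Let $\Sigma=\Sigma_0\times(0,\frac12)$, where $\Sigma_0$ is a bounded, open, semialgebraic set, and let $\rho$ be the last coordinate. Let $G$ be a continuous constructible function on $\Sigma$ and let $\beta\in\Q$. Suppose that $|G|\leq C_\epsilon\rho^{\beta-\epsilon}$ for all $\epsilon>0$. Then there is an integer $\nu\geq 0$ with the following properties:
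\begin{enumerate}
\item[(i)] We have $|G|\leq C\rho^\beta|\log\rho|^\nu$ on $\Sigma$.
\item[(ii)] If $\nu>0$, then there are $c>0$ and a real analytic arc $z\mapsto(v(z),z^q)$, with $q\geq 1$, defined around $0\in\R$, such that for small $z>0$ the arc lies in $\Sigma$ and $|G|\geq c\rho^\beta|\log\rho|^\nu$ along it.
\end{enumerate}
\end{lem}

\begin{proof}
Apply (C2) to $\rho$ and to the subanalytic functions that occur in an expression for $G$. Around each point of each closed cube, we recenter the coordinates and consider the orthants separately. We also replace the coordinates by suitable powers, to clear the denominator of $\beta$. By compactness, a dense subset of $\Sigma$ is covered by the images of finitely many cubes $(0,\delta)^l$, with $\delta<1$, on which
$$\rho=u_1^{q_1}\cdots u_l^{q_l}\cdot(\text{unit})\quad\text{and}\quad\rho^{-\beta}G=\sum_{a\in\Z^l}u^ap_a(\log u_1,\ldots,\log u_l).$$
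Here $q_i\geq 0$, the exponents $a$ are bounded below, and the $p_a$ are polynomials of bounded degree. The Laurent series multiplying each monomial in the $\log u_i$ converges on a polydisc of radius $>\delta$, away from the coordinate hyperplanes. Such expansions are unique, as one sees by letting one variable at a time tend to $0$.

Let $u_i\to 0$, with the other coordinates fixed and general. By hypothesis, $\rho^{-\beta}G=O(u_i^{-\epsilon})$ for all $\epsilon>0$, and this function is bounded if $q_i=0$. It follows that $p_a=0$ unless $a\in\Z_{\geq 0}^l$, and that $p_a$ does not involve $\log u_i$ if $a_i=q_i=0$.

Put $S(a)=\{i\mid a_i=0\}$. Let $\nu\geq 0$ be the largest total degree of a polynomial $p_a$ in the variables $\log u_i$ with $i\in S(a)$, taken over all $a$ and all cubes. If $a_i\geq 1$, then $u_i^{a_i}|\log u_i|^N\leq C_N\delta^{a_i}$. If $q_i>0$, then $|\log u_i|\leq C|\log\rho|$. Summing over $a$, we obtain (i) on each cube, and hence on $\Sigma$ by continuity.

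Suppose that $\nu>0$ is achieved by $p_a$, and let $S=S(a)$. The sum of the terms $u^bp_b$ with $S\subseteq S(b)$ is a polynomial of degree exactly $\nu$ in the $\log u_i$, $i\in S$, whose coefficients are functions of the other coordinates. Fix general values for those coordinates, so that the part of degree $\nu$ is a nonzero form. Choose positive integers $(w_i)_{i\in S}$ at which this form does not vanish, and put $u_i=z^{w_i}$ for $i\in S$. As $z\to 0^+$, all other terms tend to $0$, so $\rho^{-\beta}G$ is asymptotic to a nonzero multiple of $(\log z)^\nu$. Since $p_a$ involves $\log u_i$ for some $i\in S$, we have $q_i>0$ for this $i$, and thus $\rho\to 0$. After an analytic change of the parameter, we have $\rho=z^q$. This gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_sharp}]
In view of Proposition~\ref{prop_eps}(ii), it remains to prove (\ref{eq_sharp}). For an integer $\nu\geq 0$, we say that $(*_\nu)$ holds if there are an open cube $V'\subseteq V$ around $x_0$ and constants $M\geq M_0$ and $C$ such that
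\begin{equation}\label{eq_star}
|G_\varphi(t,\rho)|\leq C\|\varphi\|_{C^M}\,\rho^{2\alpha}|\log\rho|^\nu
\end{equation}
for all $t\in B$, $0<\rho<\frac12$, and $\varphi\in C_c^\infty(V')$. By approximation, the inequality then holds for all $\varphi\in C_c^M(V')$.

\medskip

\noindent{\bf Step 1. Property $(*_\nu)$ holds for some $\nu$}. Start with any open cube $V'\subseteq V$ around $x_0$ and any $M\geq M_0$. Let $\psi$ be a piecewise polynomial function of class $C^M$, with compact support in $V'$ and equal to $1$ on a smaller cube $V''$ around $x_0$. Using the real coordinates $x_1,\ldots,x_{2n}$ on $V$, put
$$\varphi_a(x)=\psi(x)\prod_{i=1}^{2n}\frac{\max\{x_i-a_i,0\}^{M+1}}{(M+1)!}\quad\text{for}\quad a\in\overline V.$$
The map $a\mapsto\varphi_a$ is continuous for the $C^M$ norm. By Taylor's formula, every $\varphi\in C_c^\infty(V'')$ can be written as
\begin{equation}\label{eq_spline}
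\varphi=\int_V\varphi_a\cdot\big((\partial_1\cdots\partial_{2n})^{M+2}\varphi\big)(a)\,da.
\end{equation}
The function $(a,t,\rho)\mapsto G_{\varphi_a}(t,\rho)$ on $V\times B\times(0,\frac12)$ is continuous, and it is constructible by (C1). By (\ref{eq_Geps}), Lemma~\ref{lem_constr} applies to it with $\beta=2\alpha$. Let $\nu'$ be the resulting integer. Part (i) of that lemma and (\ref{eq_spline}) give $(*_{\nu'})$, with the cube $V''$ and the order $2n(M+2)$.

\medskip

\noindent{\bf Step 2. Lowering the exponent}. Suppose that $(*_\nu)$ holds for some $\nu>d$, and run Step~1 with the corresponding $V'$ and $M$. We claim that $\nu'<\nu$.

Otherwise, Lemma~\ref{lem_constr}(ii) gives $c>0$ and an analytic arc $\big(a(z),t(z),z^q\big)$ such that, with $\rho=z^q$,
\begin{equation}\label{eq_contra}
\big|G_{\varphi_{a(z)}}(t(z),\rho)\big|\geq c\,\rho^{2\alpha}|\log\rho|^\nu\quad\text{for small }z>0.
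\end{equation}
Let $C$ be the constant in (\ref{eq_star}), and choose $\varphi\in C_c^\infty(V')$ with $\|\varphi-\varphi_{a(0)}\|_{C^M}<c/(2C)$. The same inequality holds with $a(z)$ in place of $a(0)$ for small $z$. Applying (\ref{eq_star}) to $\varphi-\varphi_{a(z)}$, we deduce from (\ref{eq_contra}) that
$$\big|G_\varphi(t(z),\rho)\big|\geq\tfrac c2\,\rho^{2\alpha}|\log\rho|^\nu.$$
However, $t(z)$ is given by a convergent power series, so it extends to a holomorphic germ. Since $\nu>d$, this contradicts Lemma~\ref{lem_arc}. The claim follows, and after finitely many iterations we obtain $(*_d)$.

\medskip

\noindent{\bf Step 3. Conclusion}. Let $V'$ be as in $(*_d)$ and let $\varphi\in C_c^\infty(V')$. If $t\notin B$, then $|G_\varphi(t,\rho)|\leq C\rho^{2\ell}$, because $f(V)\subseteq\frac12B$ and $K(w)=O(|w|^{-2\ell})$. Therefore
$$\sup_{t\in\C^r}|G_\varphi(t,\rho)|\leq C\rho^{2\alpha}|\log\rho|^d.$$
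Since $\kappa$ is smooth and positive around $\cA$, the quotient $\chi/\kappa$ is a test function. Hence $\widehat\chi=K*L$ for a Schwartz function $L$, and
$$I_{\varphi,\chi}(t,1/\rho)=\int L(v)\,G_\varphi(t+\rho v,\rho)\,dv.$$
Taking $\rho=2^{-j}$ and using (\ref{eq_LP}), we conclude that
$$\|P_j\big(f_*(\varphi\,dx)\big)\|_\infty=O\big(2^{-j\sigma}j^d\big).$$
Since $d=\theta-1$, this is (\ref{eq_sharp}).
\end{proof}

\end{document}
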